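# There are only finitely many holomorphic vertex operator algebras of central charge 24

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are only finitely many holomorphic vertex operator algebras of central charge 24. The open case was that of zero weight-one space, where Frenkel, Lepowsky and Meurman conjectured that the moonshine module is the only example. We show that every example is determined by its Griess algebra, and that this algebra is rigid. We assume neither unitarity nor the existence of any automorphism.

## 1. Introduction

A *holomorphic* vertex operator algebra (VOA) here means a simple, rational, $C_2$-cofinite, self-contragredient VOA of CFT type over $\mathbb C$ which is its own only irreducible module. We say that it has *moonshine type* if its central charge is 24 and $V_1=0$. Its *Griess algebra* is $V_2$ with the commutative product $ab=a_{(1)}b$.

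Höhn [H1] conjectured that every genus of VOAs is finite. In particular, there should be finitely many holomorphic VOAs of each central charge.

### Previous results

Finiteness holds in central charges 8 and 16 [DM]. In central charge 24 there are exactly 70 holomorphic VOAs with $V_1\ne0$. They were predicted by Schellekens and classified by many authors; see [MS] and its references.

Frenkel, Lepowsky and Meurman [FLM] conjectured that the moonshine module $V^\natural$ is the only VOA of moonshine type. This is known under any one of the following extra hypotheses:

- the Griess algebra is that of $V^\natural$ (Dong–Griess–Lam [DGL]);
- $V$ is framed (Lam–Yamauchi [LY]);
- $V$ contains two orthogonal Ising vectors (Abe–Lam–Yamada [ALY]);
- some finite-order automorphism has a non-Fricke monstrous trace function (Carnahan–Komuro–Urano [CKU]).

Carpi and Codogni [CC] recently derived uniqueness from three other conjectures. One is the weak Harris–Morrison conjecture that the effective cone of $\overline{\mathcal M}_g$ has slope greater than 6 for all $g$. The other two concern the Monster-fixed subalgebra of $V^\natural$.

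To my knowledge, nothing so far excluded infinitely many VOAs of moonshine type, or even a continuous family. Deformation rigidity of strongly rational VOAs is itself a conjecture [LQ].

### New results

**Theorem A.** Up to isomorphism, there are only finitely many holomorphic VOAs of central charge 24.

**Theorem B.** If $V$ and $V'$ have moonshine type, then every algebra isomorphism $V_2\to V'_2$ extends uniquely to a VOA isomorphism $V\to V'$.

**Theorem C.** Let $V$ have moonshine type.

1. $\operatorname{Aut}V$ is finite.
2. $V$ has a form over a number field.
3. Among VOAs of moonshine type, $V$ is determined by its partition functions in all genera.

We do not prove the uniqueness conjecture. However, [CC] shows that the weak Harris–Morrison conjecture forces every VOA of moonshine type to have the partition functions of $V^\natural$. By C(3), that conjecture alone now implies uniqueness.

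### Method

Carnahan's proof of generalized moonshine [Ca], extending Borcherds [B1], adds a spacetime torus, quantizes, and identifies the resulting Lie algebra from its root multiplicities. As he points out, this needs almost nothing about $V$ except its character.

He uses the shape of the Lie algebra to constrain traces of automorphisms. We use it to bound the weights of generators of an unknown $V$ (§3). This lets us reduce the classification to a problem about cubic forms in 196884 variables (§4). We then show that Norton's trace identities make these cubic forms rigid (§5).

Miyamoto [Mi] has used the same Lie algebra to study $V/C_2(V)$. Section 3 overlaps with his work, and I claim no novelty for it.

## 2. Trace identities

Let $V$ have moonshine type. By Zhu's modular invariance theorem its character is $j-744$, so
$$\dim V_2=N:=196884,\qquad \dim V_3=21493760,\qquad \dim V_4=864299970 .$$
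It has a nondegenerate symmetric invariant form with $(\mathbf 1,\mathbf 1)=1$. For $u$ of weight $h$ we write $u_n=u_{(n+h-1)}$. The adjoint of $u_n$ is $(-1)^h\sum_j (L_1^ju)_{-n}/j!$.

Put $B=V_2$. For $a,b,c\in B$ write
$$R_ab=ab,\qquad (a,b,c)=(ab,c),\qquad \varepsilon_a=(a,\omega).$$
The trilinear form is symmetric, $\omega a=2a$, and $(\omega,\omega)=12$. The letters $p,q,r,x$, when used for vectors, run over an orthonormal basis of $B$. We often use $\sum_x xa\otimes x=\sum_x x\otimes xa$.

Define
$$\theta(a,b,c,d,e)=(b_{-1}a,\;c_0d_{-1}e),$$
and let $\Theta$ be its alternation. Below, Sym is the sum of the distinct terms obtained by permuting the arguments, and Cyc is the sum over the five cyclic shifts. The following identities hold.

$$\operatorname{Tr}R_a=32814\,\varepsilon_a\tag{T1}$$

$$\operatorname{Tr}R_aR_b=4620(a,b)+5084\,\varepsilon_a\varepsilon_b\tag{T2}$$

$$\operatorname{Tr}R_aR_bR_c=900(a,b,c)+620\operatorname{Sym}(a,b)\varepsilon_c+744\,\varepsilon_a\varepsilon_b\varepsilon_c\tag{T3}$$

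$$\begin{aligned}\operatorname{Tr}R_aR_bR_cR_d={}&166(ab,cd)-116(ac,bd)+166(ad,bc)\\&+114\operatorname{Sym}(a,b,c)\varepsilon_d+52\operatorname{Sym}(a,b)(c,d)\\&+80\operatorname{Sym}(a,b)\varepsilon_c\varepsilon_d+104\,\varepsilon_a\varepsilon_b\varepsilon_c\varepsilon_d\end{aligned}\tag{T4}$$

$$\begin{aligned}\operatorname{Tr}R_aR_bR_cR_dR_e={}&\operatorname{Cyc}\big[30(ab,c,de)+4(ad,c,be)-22(ae,c,bd)\big]\\&+\operatorname{Cyc}\big[\big(20(ab,cd)-14(ac,bd)+20(ad,bc)\big)\varepsilon_e\big]\\&+8\operatorname{Sym}(a,b,c)(d,e)+14\operatorname{Sym}(a,b,c)\varepsilon_d\varepsilon_e\\&+6\operatorname{Sym}(a,b)(c,d)\varepsilon_e+10\operatorname{Sym}(a,b)\varepsilon_c\varepsilon_d\varepsilon_e\\&+14\,\varepsilon_a\varepsilon_b\varepsilon_c\varepsilon_d\varepsilon_e+\kappa\,\Theta(a,b,c,d,e)\end{aligned}\tag{T5}$$

Here $\kappa$ is a constant independent of $V$. Norton [No] found these identities for the Monster's algebra. In this form they are the case $c=24$, $d=196884$ of Matsuo's theorem [Ma, Theorem 2.1]. Höhn [H2, §§2–3] shows that Matsuo's proof needs only the conformal design property, and that every VOA of moonshine type has this property.

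We need $\kappa\ne0$, which can be checked in $V^\natural$. By [FLM], $V^\natural_2$ is the sum of $S^2\mathbb C^{24}$, of 98280 lines, and of $\mathbb C^{24}\otimes\mathbb C^{4096}$. A symmetric matrix $A$ in the first summand acts as a derivation on that summand, diagonally on the lines, and as $A/2$ plus a scalar on the last summand. So the alternation of $\operatorname{Tr}R_{A_1}\cdots R_{A_5}$ is $28+4096/2^5=156$ times that of $\operatorname{tr}A_1\cdots A_5$. The latter is nonzero at
$$E_{11},\quad E_{12}+E_{21},\quad E_{22},\quad E_{23}+E_{32},\quad E_{13}+E_{31}.$$
Every term on the right of (T5) except the last has zero alternation, so $\kappa\neq0$.

**Definition.** A *Norton algebra* is an $N$-dimensional commutative complex algebra with a nondegenerate invariant symmetric form and an element $\omega$ such that:

- $\omega a=2a$ and $(\omega,\omega)=12$;
- (T1)–(T4) hold;
- (T5) holds with some alternating form in place of $\kappa\Theta$.

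Let $B$ be a Norton algebra. We identify tensors with multilinear forms. Define a self-adjoint operator on $B\otimes B$ by
$$X(a\otimes b)=\sum_x xa\otimes xb,\qquad\text{so that}\qquad (X(a\otimes b),c\otimes d)=(ac,bd).$$
Let $H\subset S^2B$ consist of the tensors killed by multiplication $B\otimes B\to B$ and by contraction with $\omega$.

**Lemma 1.**

1. On $\Lambda^2B$ we have $X^2=282X$, and $X$ has rank $21296876$.
2. $X$ preserves $H$. On $H$ we have $X^2=50X+104$, and $X+2$ has rank $842609326$.

*Proof.* The space $H$ is the orthogonal complement in $S^2B$ of the span $E$ of the tensors
$$\Delta b=\sum_x x\otimes xb,\qquad \sigma b=b\otimes\omega+\omega\otimes b .$$
By (T2), the Gram matrix of the pair $(\Delta,\sigma)$ is $\left(\begin{smallmatrix}4620&4\\4&24\end{smallmatrix}\right)$ on $\omega^\perp$ and $\left(\begin{smallmatrix}65628&4\\4&48\end{smallmatrix}\right)$ on $\mathbb C\omega$. Hence $S^2B=H\oplus E$ and $\dim E=2N$, so $\dim H=19381359402$.

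Directly, $X\sigma b=4\Delta b$. By (T3) and (T2),
$$X\Delta b=900\Delta b+620\sigma b\quad(b\perp\omega),\qquad X\Delta\omega=4620\Delta\omega+5084\sigma\omega .$$
Thus $X$ preserves $E$ and $H$, and $\operatorname{Tr}X|_E=900(N-1)+4620=177199320$.

Next, $(X^2(a\otimes b),c\otimes d)=\operatorname{Tr}R_aR_cR_dR_b$. By (T4) this gives $X^2=(166+116)X$ on $\Lambda^2B$, and $X^2=(166-116)X+2\cdot52$ on $H$.

By (T1) and (T2), the traces of $X$ and of $X$ composed with the flip are
$$12\cdot32814^2=12921103152,\qquad 4620N+12\cdot5084=909665088 .$$
So $X$ has trace $6005719032=282\cdot21296876$ on $\Lambda^2B$, and trace $6915384120$ on $S^2B$. On $H$, the operator $X+2$ is diagonalizable with eigenvalues 0 and 54. Its trace is
$$6915384120-177199320+2\dim H=54\cdot842609326.\qquad\square$$

## 3. Adding a torus and quantizing

Let $V$ have moonshine type. Let $M_h$ be the irreducible Virasoro module of central charge 24 and lowest weight $h$. By the Kac determinant formula, $M_h$ is a Verma module for $h>0$, and $M_0$ is the universal vacuum module. Splitting off orthogonal summands in order of lowest weight gives
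$$V=\bigoplus_h P_h\otimes M_h,$$
where $P_h$ is the space of primary vectors of weight $h$. The character gives
$$\dim P_2=196883,\qquad \dim P_3=21296876,\qquad \dim P_4=842609326.$$

Let $I\!I_{1,1}=\mathbb Z^2$, with $(m,n)$ of norm $-2mn$, and let $\pi_\alpha$ be the Fock module of momentum $\alpha$. For a Virasoro module $M$ with an invariant form, the *physical states* of momentum $\alpha$ are the primary vectors of weight 1 in $M\otimes\pi_\alpha$. Let $Q_\alpha(M)$ be their quotient by the radical of the pairing with physical states of momentum $-\alpha$. We use two facts from [B1, §§5–7] and [Ca, §§3.2, 3.4].

**(Q1)** (No-ghost theorem.) For $(m,n)\ne0$, we have $\dim Q_{(m,n)}(M_h)=\dim (M_h)_{mn+1}$.

**(Q2)** The space $\mathfrak m=\bigoplus_\alpha Q_\alpha(V)$, with bracket induced by the zeroth product of $V\otimes V_{I\!I_{1,1}}$, is a Borcherds–Kac–Moody algebra. Its simple roots are $(1,n)$ for $n=-1,1,2,\dots$.

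The proof of (Q2) applies to every $V$ of moonshine type. The Cartan subalgebra is Lorentzian of rank two, root norms are at most 2, and no root has norm zero because $V_1=0$. So the recognition theorem ([B2]; [Ca, Lemma 3.4.2]) applies. By (Q1), the root multiplicities are those of the monster Lie algebra, and these determine the simple roots [Ca, Lemma 3.4.4].

**Proposition 2.** $V$ is strongly generated by $V_2\oplus V_3$, and $V_3$ is spanned by the vectors $a_{-1}b$ with $a,b\in B$.

*Proof.* Let $C_1$ be the span of $L_{-1}V$ and all $u_{(-k)}v$ with $k\ge1$ and $u,v$ of positive weight. By [KL], strong generation follows if $V_w\subset C_1$ for all $w\geq4$.

*Weights $w\ge5$.* Put $n=\lfloor w/2\rfloor$, so that $n+2<w\le 2n+1$. Let $F$ be the span of all $u_{(j)}v$ with $j\in\mathbb Z$ and $\operatorname{wt}u+\operatorname{wt}v\le n+2$. The commutator formula shows that $L_kF\subset F$ for $k\ge0$. So the Virasoro submodule $A$ generated by $F$ satisfies
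$$A\subset F+\sum_{k>0}L_{-k}V.$$

By (Q2),
$$\mathfrak m_{(2,n)}=\sum_{i+j=n}[\mathfrak m_{(1,i)},\mathfrak m_{(1,j)}].$$
A physical state of momentum $(1,i)$ lies in $V_{\le i+1}\otimes\pi_{(1,i)}$. Hence every class in $\mathfrak m_{(2,n)}$ has a physical representative in $A\otimes\pi_{(2,n)}$.

Write $A=\bigoplus_h A^h\otimes M_h$ with $A^h\subset P_h$. We have shown that
$$\bigoplus_h A^h\otimes Q_{(2,n)}(M_h)=\bigoplus_h P_h\otimes Q_{(2,n)}(M_h).$$
By (Q1), $A^h=P_h$ for $h\le2n+1$. Therefore $V_w\subset A$.

A spanning vector $u_{(j)}v$ of $F$ of weight $w$ has $j\le n+1-w\le-2$, so it lies in $C_1$. The weight-$w$ vectors in $L_{-k}V$ also lie in $C_1$. Thus $V_w\subset C_1$.

*Weights 3 and 4.* For $a,b\in B$, skew symmetry and the commutator formula give
$$a_{-1}b+b_{-1}a=L_{-1}(ab),\tag{1}$$
$$[a_m,b_n]=(a_{-1}b)_{m+n}+(m+1)(ab)_{m+n}+\tbinom{m+1}3(a,b)\delta_{m+n,0}.\tag{2}$$
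Comparing (2) for $(m,-m)$ and for $(0,0)$, and using $V_1=0$, we obtain
$$(a_{-1}b,c_{-1}d)=(ab,cd)+(ac,bd)-(ad,bc),\tag{3}$$
$$(a_{-2}b,c_{-2}d)=(ab,cd)+2(ac,bd)-(ad,bc)+(a,c)(b,d)+(a,d)(b,c).\tag{4}$$

Since $L_1a_{-1}b=2ab$, the map $a\otimes b\mapsto a_{-1}b$ sends $\Lambda^2B$ into $\ker L_1|_{V_3}=P_3$. By (3), its Gram operator is $2X$, which has rank $\dim P_3$ by Lemma 1. So its image is $P_3$. As $V_3=P_3+\omega_{-1}B$, the assertion about $V_3$ follows.

We also have
$$L_1a_{-2}b=3a_{-1}b,\qquad L_2a_{-2}b=4ab+\varepsilon_ab+\varepsilon_ba.$$
With (1), this shows that $a\otimes b\mapsto a_{-2}b$ sends $H$ into $P_4$. By (4), its Gram operator is $X+2$, which has rank $\dim P_4$. Thus $P_4\subset C_1$, and so
$$V_4=P_4+L_{-1}V_3+L_{-2}V_2\subset C_1.\qquad\square$$

## 4. Proof of Theorem B

Let $\phi:V_2\to V_2'$ be an algebra isomorphism. It preserves the identity element $\omega/2$. By (T1) it preserves $\varepsilon$, and hence the form $(a,b)=\varepsilon_{ab}/2$.

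By (3) and Proposition 2, the rules $\mathbf 1\mapsto\mathbf 1$ and $a_{-1}b\mapsto(\phi a)_{-1}\phi b$ extend $\phi$ to an isometry from $W=V_{\le3}$ onto $V'_{\le3}$. Call a scalar expression in homogeneous elements of $W$ *preserved* if its value is unchanged when $\phi$ is applied to all its arguments.

**Step 1. The numbers $(w,u_nv)$ with $u,v,w\in W$ are preserved.**

The case $u=\mathbf 1$ is trivial. Let $u\in B$. Unless $v$ and $w$ both have weight 3, the claim follows from the definition of $\phi$, from $u_{-3}\mathbf 1=\omega_{-1}u$, and by taking adjoints. The remaining case says that $\theta$ is preserved.

Equations (1) and (2) give
$$c_0(d_{-1}e+e_{-1}d)=\omega_{-1}(c(de))+c_{-1}(de),$$
$$c_0d_{-1}e+d_0c_{-1}e=d_{-1}(ce)+c_{-1}(de)+(cd)_{-1}e .$$
So the symmetrizations of $\theta$ in $(d,e)$ and in $(c,d)$ are preserved. Since $\theta(a,b,c,d,e)=\theta(e,d,c,b,a)$, the same holds for $(a,b)$ and $(b,c)$.

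Therefore $\theta-\phi^*\theta'$ is alternating, and so equals $\Theta-\phi^*\Theta'$. This is zero by (T5), because $\kappa\ne0$.

For $u$ of weight 3, use the identity $(a_{-1}b)_n=a_0b_n-b_na_0-(ab)_n$ from (2). It involves no intermediate vector outside $W$.

**Step 2. If $u^1,\dots,u^4\in W$ have weights $h_i$ with $\sum h_i\le11$, then $(u^2_mu^1,u^3_nu^4)$ is preserved.**

The series $(u^1,Y(u^2,1)Y(u^3,z)u^4)$ is the expansion at 0 of a rational function with poles only at $0,1,\infty$. Its expansions at 1 and $\infty$ are
$$(u^1,Y(Y(u^3,z-1)u^2,1)u^4),\qquad (u^1,Y(u^3,z)Y(u^2,1)u^4).$$
In these three expansions, intermediate vectors of weight $k$ contribute multiples of
$$z^{k-h_3-h_4},\qquad (z-1)^{k-h_2-h_3},\qquad (1/z)^{k+h_3-h_1}.$$
By Step 1, the terms with $k\le3$ are preserved.

Take the difference of the rational functions for $V$ and $V'$. Its orders of vanishing at $0,1,\infty$ add up to at least $12-\sum h_i>0$, and it has no other poles. So it is zero. The claim follows by taking coefficients and using the formula for the adjoint of $u^2_m$.

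**Step 3. The singular products of elements of $W$ have the same expressions in $V$ and $V'$.**

By Proposition 2, $V_{\le5}$ is spanned by vectors $s_{(-k)}t$ with $k\ge1$, $s,t\in W$ and $\operatorname{wt}s+\operatorname{wt}t\le5$. The same holds in $V'$. For $u,v\in W$ and $j\ge0$, the vector $u_{(j)}v$ has weight at most 5. So we can write
$$u_{(j)}v=\sum_i s^i_{(-k_i)}t^i,\qquad \operatorname{wt}s^i+\operatorname{wt}t^i<\operatorname{wt}u+\operatorname{wt}v.\tag{5}$$
Pairing either side with a spanning vector involves four elements of $W$ of total weight at most $6+5=11$. By Step 2 and nondegeneracy, (5) remains true in $V'$ after $\phi$ is applied to all arguments.

**Step 4. All numbers $(\mathbf 1,u^1_{n_1}\cdots u^k_{n_k}\mathbf 1)$ with $u^i\in V_2\cup V_3$ are preserved.**

Use induction on $\sum\operatorname{wt}u^i$, starting with the empty product. By the commutator formula and (5), each $[u_m,v_n]$ is a locally finite sum of products of at most two modes of smaller total weight. The coefficients are the same in $V$ and $V'$.

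By induction, the difference between the values in $V$ and $V'$ is therefore unchanged when we permute the modes. If $\sum n_i\ne0$, both values are zero. Otherwise some $n_i\ge0$. Move that mode to the right, where it kills $\mathbf 1$. The difference is zero.

**Conclusion.** Taking adjoints, we see that all inner products between monomials $u^1_{n_1}\cdots u^k_{n_k}\mathbf 1$ are preserved. These monomials span $V$, and their counterparts span $V'$. So sending each monomial to its counterpart defines a bijective isometry. It intertwines the fields of the generators and preserves $\mathbf 1$ and $\omega$. Hence it is a VOA isomorphism. It is unique because $V_2$ generates $V$. $\square$

## 5. Norton algebras are rigid

Fix an $N$-dimensional nondegenerate quadratic space $B$ and a vector $\omega$ of norm 12. The Norton algebra structures on these data form a closed subvariety $\mathcal N\subset S^3B$. The orthogonal group $G=O(\omega^\perp)$ acts on it. For $D\in\operatorname{Lie}G$, the corresponding tangent vector is, up to sign,
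$$f^D(a,b,c)=(Da,b,c)+(a,Db,c)+(a,b,Dc).$$

**Theorem 3.** At every point of $\mathcal N$, the map $D\mapsto f^D$ is an isomorphism from $\operatorname{Lie}G$ onto the Zariski tangent space.

*Proof.* A tangent vector is a symmetric trilinear form $f$ with $f(\omega,\cdot,\cdot)=0$ that satisfies the linearized trace identities. Define self-adjoint operators $f_a$ by $(f_ab,c)=f(a,b,c)$.

We first normalize $f$ by subtracting some $f^D$. We then compute one auxiliary form $Kf$ in two ways, and obtain two different multiples of $f$.

**Step 1. Normalization.** The linearization of (T2) says that $s(a,b)=\operatorname{Tr}f_aR_b$ is skew. Also $s(\omega,\cdot)=0$.

For $D\in\operatorname{Lie}G$ put $t(a,b)=(Da,b)$. Since $f^D_a=R_{Da}+[R_a,D]$, we have
$$\operatorname{Tr}f^D_aR_b=4620(Da,b)-2\operatorname{Tr}DR_aR_b=\big((4620-2X)t\big)(a,b).$$
By Lemma 1, $4620-2X$ has eigenvalues 4620 and 4056 on $\Lambda^2B$, so it is invertible. Hence $D\mapsto f^D$ is injective.

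Every skew form $t$ satisfies $(Xt)(\omega,b)=2\sum_x t(x,xb)=0$. So $t=(4620-2X)^{-1}s$ vanishes on $\omega$ and comes from some $D\in\operatorname{Lie}G$. Subtracting $f^D$, we may assume that
$$\sum_x f(x,xb,c)=0\qquad\text{for all }b,c.\tag{6}$$
Thus $f(\cdot,\cdot,c)\in H$ for every $c$. Taking $b=\omega$ shows that $f$ is traceless. It remains to prove that $f=0$.

**Step 2. The cubic identity.** Let $X_{ij}$ denote $X$ acting on slots $i$ and $j$ of a trilinear form. For example,
$$X_{12}f(a,b,c)=\sum_x f(xa,xb,c)=\operatorname{Tr}f_cR_aR_b .$$
Put $S=X_{12}+X_{13}+X_{23}$. The linearization of (T3), together with Lemma 1, gives
$$Sf=900f,\qquad X_{ij}^2f=50X_{ij}f+104f.\tag{7}$$

Evaluate $Sf=900f$ at $(x,xb,c)$ and sum over $x$. The terms $f$ and $X_{12}f$ contribute zero, because $X$ preserves $H$. The other two terms contribute equally. Hence
$$\sum_xX_{13}f(x,xb,c)=\sum_xX_{23}f(x,xb,c)=0.\tag{8}$$

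Define a symmetric trilinear form
$$Kf(a,b,c)=\sum_{p,q,r}(p,q,r)\,f(pa,qb,rc).$$
By (8), $Kf(\omega,b,c)=2\sum_qX_{13}f(q,qb,c)=0$.

In Steps 3 and 4 we take $a,b,c\perp\omega$, and forms written without arguments are evaluated at $(a,b,c)$.

**Step 3. The quartic identity.** Evaluate the linearization of (T4) at the ordered quadruple $(x,a,xc,b)$ and sum over $x$.

On the left, $f$ replaces one of the four factors $R$. Replacing $R_x$ or $R_{xc}$ gives $Kf$. Replacing $R_a$ gives
$$\sum_x\operatorname{Tr}R_xf_aR_{xc}R_b=\sum_{p,q}f(a,p,q)\operatorname{Tr}R_pR_bR_qR_c=332X_{23}f+104f,$$
by (T4) and (6). Replacing $R_b$ gives $332X_{13}f+104f$ in the same way.

On the right, the linearization of $(uv,wz)$ is $f(u,v,wz)+f(w,z,uv)$. The contributions are as follows.

- Each term with coefficient 166 gives $166(X_{13}+X_{23})f$.
- The term with coefficient $-116$ gives $-116\cdot4620f$. Here we use (6) and the identity $\sum_xx(xc)=4620c$, which follows from (T2).
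- The terms with coefficient 114 containing $\varepsilon_x$ or $\varepsilon_{xc}$ give $114\cdot2f$ each. The other two vanish.

The remaining terms do not involve the product. Thus $2Kf+208f=(-535920+456)f$, that is,
$$Kf=-267836\,f.\tag{9}$$
Both sides vanish when an argument is $\omega$, so (9) holds on all of $B^3$.

**Step 4. The quintic identity.** Expanding the definitions gives
$$X_{12}Kf=\sum_{p,q,r}f(p,q,rc)\operatorname{Tr}R_aR_pR_rR_qR_b .$$
Substitute (T5) itself, without linearizing. The following terms contribute zero:

- the alternating term, because $f(p,q,rc)$ is symmetric in $p,q$;
- terms containing $\varepsilon_a$, $\varepsilon_b$, $\varepsilon_p$ or $\varepsilon_q$;
- terms containing $pq$, $(p,q,\cdot)$, $(p,q)$, $(p,r)$ or $(q,r)$, by (6).

The table lists all other terms, merging those related by $p\leftrightarrow q$.

| Term | Total coefficient | Sum against $f(p,q,rc)$ |
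|---|---|---|
| $(ap,r,bq)$ | $30+4$ | $Kf$ |
| $(br,p,aq)$ | $4-22$ | $X_{23}X_{12}f$ |
| $(ar,p,bq)$ | $4-22$ | $X_{13}X_{12}f$ |
| $(bq,a,pr)$ | $30-22$ | $X_{12}X_{13}f$ |
| $(aq,b,pr)$ | $30-22$ | $X_{12}X_{23}f$ |
| $(ab,p,qr)$ | $30+30$ | $0$, by (8) |
| $(ap,bq)\varepsilon_r$ | $20-14$ | $2X_{12}f$ |
| $(a,p)(b,q,r)$ | $8+8$ | $X_{23}f$ |
| $(b,p)(a,q,r)$ | $8+8$ | $X_{13}f$ |
| $(a,p)(b,q)\varepsilon_r$ | $6+6$ | $2f$ |

For example, the second row is
$$\sum_{q,r}f\big((br)(aq),q,rc\big)=\sum_{x,r}f\big(x(br),xa,rc\big)=\sum_rX_{12}f(a,rb,rc)=X_{23}X_{12}f.$$
Adding the rows gives
$$\begin{aligned}X_{12}Kf={}&34Kf-18(X_{13}+X_{23})X_{12}f+8X_{12}(X_{13}+X_{23})f\\&+12X_{12}f+16(X_{13}+X_{23})f+24f.\end{aligned}$$
Now sum over the three choices of a pair of slots:
$$SKf=102Kf-10\Big(S^2-\sum_{i<j}X_{ij}^2\Big)f+44Sf+72f.$$
By (7) and (9), we have $SKf=900Kf$ and $\sum X_{ij}^2f=45312f$. Therefore
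$$798\,Kf=-7607208\,f .$$
But (9) gives $798\,Kf=-213733128\,f$. Hence $f=0$. $\square$

**Corollary 4.** $G$ has finitely many orbits on $\mathcal N$, and all stabilizers are finite.

*Proof.* This is the usual open-orbit argument of Weil and Nijenhuis–Richardson. By Theorem 3, stabilizers have zero Lie algebra, so they are finite.

Let $Z$ be an irreducible component of $\mathcal N$. By Theorem 3, $\dim Z\le\dim G$. The identity component $G^0$ preserves $Z$, and each of its orbits has dimension $\dim G$. So every $G^0$-orbit in $Z$ is dense and open, and $Z$ is a single orbit. There are finitely many components. $\square$

## 6. Proofs of Theorems A and C

**Theorem A and C(1).** The Griess algebra of a VOA of moonshine type determines a $G$-orbit in $\mathcal N$. By Theorem B, this orbit determines $V$, and the stabilizer of a point in it is $\operatorname{Aut}V$. By Corollary 4 there are finitely many such $V$, each with finite automorphism group. Adding the 70 VOAs with $V_1\ne0$ proves Theorem A. $\square$

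**C(2).** Take the standard form on $\mathbb C^N$ and $\omega=(2,2,2,0,\dots,0)$. Then $\mathcal N$ is defined over $\mathbb Q$, so each component has an algebraic point. Hence $V_2$ has an orthonormal basis whose structure constants lie in a number field $k$.

For $\gamma\in\operatorname{Aut}(\mathbb C/k)$, the conjugate $V^\gamma$ has moonshine type and has the same structure constants. By Theorem B, all inner products between monomials in the modes of this basis are fixed by every such $\gamma$. They therefore lie in $k$. By nondegeneracy of the form, the $k$-span of these monomials is a $k$-form of $V$. $\square$

**C(3).** Consider the term of the genus $g$ partition function in which weight-two states run through all $g$ handles. Up to a factor independent of $V$, it is the rational function
$$Z_g=\sum_{x_1,\dots,x_g}\big(\mathbf 1,\;Y(x_1,z_1)Y(x_1,w_1)\cdots Y(x_g,z_g)Y(x_g,w_g)\mathbf 1\big),$$
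where each $x_i$ runs over an orthonormal basis of $V_2$. We show that the functions $Z_g$ determine $V$.

Let $\Gamma$ be a connected trivalent graph with first Betti number $g$. Let $\Gamma(V)$ be the complete contraction along $\Gamma$ of copies of the cubic form $(a,b,c)$. Cutting $g$ suitable edges leaves a tree with $2g$ leaves. Inside correlation functions,
$$Y(ab,w)=\operatorname{Res}_{z=w}(z-w)Y(a,z)Y(b,w),$$
and the two-point function is $(a,b)(z-w)^{-4}$. So $\Gamma(V)$ is obtained from $Z_g$ by iterated residues that depend only on the tree and the pairing of its leaves.

By the first fundamental theorem of invariant theory, these graph contractions generate the polynomial invariants of $O(B)$ on $S^3B$. Such invariants separate closed orbits.

Identity (T1) expresses $\omega$ linearly in the cubic form, so $O(B)\cdot\mathcal N$ is closed in $S^3B$. All orbits in this set have the same dimension, because their stabilizers are finite. Hence all of them are closed. Thus the $Z_g$ determine the Griess algebra, and by Theorem B they determine $V$. $\square$
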